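\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,mdframed}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\CC}{\mathcal C}
\newcommand{\cost}{\operatorname{cost}}
\setlist{itemsep=2pt,topsep=4pt}

\title{A $2^{O(k^2)}n^{O(1)}$-Time Algorithm for Disjoint Paths\\ on Planar Digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study \textsc{Disjoint Paths} on planar digraphs with $k$ terminal pairs, and solve it deterministically in time $2^{O(k^2)}n^{O(1)}$. The best previous fixed-parameter bound, due to Cygan, Marx, Pilipczuk, and Pilipczuk (FOCS 2013), was $2^{2^{O(k^2)}}n^{O(1)}$. Our bound matches the best dependence on $k$ known for undirected planar graphs. We cut the plane along curves on which the directions of the arcs rarely alternate, and use an Euler-type count of corners to group the pieces of a solution into few bands of parallel paths. A wide band forces the solution to spiral, and we show that a minimum-cost flow that ignores the pairing of the terminals must spiral in almost the same way. After computing this flow, only $2^{O(k^2)}n^{O(1)}$ homology classes need to be tested with Schrijver's algorithm.
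\end{abstract}

\section{Introduction}

Connecting prescribed pairs of vertices by disjoint paths is one of the basic routing problems. In \textsc{Disjoint Paths}, we are given a graph $G$ and terminal pairs $(s_1,t_1),\dots,(s_k,t_k)$, and we seek vertex-disjoint paths $P_1,\dots,P_k$ such that $P_i$ leads from $s_i$ to $t_i$. The statement is the same for undirected and directed graphs, but the known algorithms are far apart.

On undirected graphs, the problem is fixed-parameter tractable by the work of Robertson and Seymour~\cite{RS95}. For planar graphs, Adler et al.~\cite{Adler17} obtained running time $2^{2^{O(k)}}n^{O(1)}$. Lokshtanov, Misra, Pilipczuk, Saurabh, and Zehavi~\cite{LMPSZ20} lowered this to $2^{O(k^2)}n^{O(1)}$, and Cho, Oh, and Oh~\cite{COO23} made the dependence on $n$ linear. See~\cite{COW26} for recent work on other surfaces.

On digraphs, the problem is NP-hard already for $k=2$~\cite{FHW80}. Planarity helps: Schrijver~\cite{Sch94} showed that a solution in a given homology class can be found in polynomial time, and obtained an $n^{O(k)}$-time algorithm by listing the classes. Cygan, Marx, Pilipczuk, and Pilipczuk~\cite{CMPP13} then proved fixed-parameter tractability, with running time $2^{2^{O(k^2)}}n^{O(1)}$. They remarked that a double-exponential bound was to be expected while nothing better was known for undirected planar graphs. That obstacle was removed in 2020, but the directed bound has not been improved (see, e.g., the account in~\cite{BM26}). To our knowledge, it has remained open whether time $2^{k^{O(1)}}n^{O(1)}$ is possible.

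The undirected algorithm does not carry over. It first reduces the treewidth to $2^{O(k)}$ and then works with small separators. In a digraph one obtains only cuts along which the direction of the arcs changes few times, and a solution may cross such a cut arbitrarily often.

\paragraph{Our results.}
We close the gap between the directed and the undirected bounds.

\begin{theorem}[main theorem]\label{thm:main}
\textsc{Disjoint Paths} on planar digraphs can be solved deterministically in time
\[
2^{O(k^2)}n^{O(1)}.
\]
\end{theorem}

Beyond textbook facts on flows and on curves in surfaces, the only result we use without proof is Schrijver's algorithm for a single homology class.

\paragraph{Alternation and bands.}
We use a counting identity from the recent algorithm of Lokshtanov, Saurabh, and Xue~\cite{LSX26} for \textsc{Directed Feedback Vertex Set} on planar digraphs. They relate the alternation of arcs around vertices to the shapes of faces by an Euler-type identity. They then make guesses only where arcs alternate, and leave the rest of the solution to a polynomial-time algorithm. Our division of the work is similar. We construct a \emph{skeleton}, a system of curves of small alternation that cuts the sphere into discs and a few annuli. Decompositions of this kind were introduced in~\cite{CMPP13}. In each disc, the identity of~\cite{LSX26} groups the pieces of a solution into few \emph{bands} of parallel, equally directed paths. The bands may be very wide, but we will not need to guess their widths.

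\paragraph{Following a minimum-cost flow.}
Let $Q$ be a set of $k$ disjoint paths from the sources to the sinks, in \emph{any} pairing, that crosses the skeleton as rarely as possible. It is a minimum-cost flow. Let $P$ be a true solution chosen in the same way. A wide band of $P$ yields a spiral, an annulus that $P$ crosses in one direction only. The flow $Q$ has to cross this annulus too. It cannot make many fewer turns than $P$, since we could then use it to unwind $P$ by a full turn, which preserves the pairing. As $Q$ is no more expensive than $P$, it cannot make many more turns either. We deduce that, outside the annuli of the skeleton, $P$ and $Q$ cross few times up to homotopy.

\paragraph{Alternating cycles.}
The annuli of the skeleton contain many concentric cycles of alternating orientation. We show that a minimal solution cannot pass $d=2^{O(k+\sqrt{\log n})}$ such cycles and then turn back. The rerouting steps are those of~\cite{Adler17,CMPP13}, and the bound proved in~\cite{CMPP13} is $2^{O(k^2)}$. Allowing a mild dependence on $n$ gives a short proof, and it is affordable because $d^{O(k)}\le 2^{O(k^2)}n^{O(1)}$. As in~\cite{CMPP13}, we then reroute the solution so that it winds around each annulus about as often as a computable reference does.

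\paragraph{The algorithm.}
From $Q$, the skeleton, and these references we build a tree on the terminals that some solution crosses $d^{O(1)}$ times up to homotopy. Following~\cite{Sch94,LMPSZ20}, we list the $d^{O(k)}$ classes with this property and test each of them.

\paragraph{Organization.}
Section~\ref{sec:prelim} introduces the terminology, and Section~\ref{sec:tools} develops the general tools. Section~\ref{sec:skeleton} constructs the skeleton. Section~\ref{sec:compare} compares a solution with a minimum-cost flow, and Section~\ref{sec:algorithm} gives the algorithm. We close with open problems in Section~\ref{sec:conclusion}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Digraphs and the problem.}
Let $G$ be a loopless digraph embedded in the sphere, with $n$ vertices and arcs in total. We treat weak components separately, so $G$ is connected. The $2k$ terminals are distinct. By attaching pendant vertices, we assume that each source $s_i$ is incident with a single, outgoing arc and each sink $t_i$ with a single, incoming arc. A \emph{terminal face} is a face incident with a terminal. A \emph{linkage} is a set of vertex-disjoint directed paths. A \emph{routing} is a linkage of $k$ paths from the sources to the sinks, and a \emph{solution} is a routing that joins $s_i$ to $t_i$ for every $i$.

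\paragraph{Curves and strands.}
Curves are piecewise linear and, where we are free to choose them, in general position. A curve is \emph{proper} if it meets $G$ only in finitely many transversal crossings with arcs. Let $A$ be a closed disc or annulus that has proper boundary and contains no terminal. When working in $A$, we subdivide the arcs at $\partial A$. The \emph{strands} of a routing $P$ in $A$ are the components of $P\cap A$. A strand is \emph{crossing} if it joins two different boundary circles, and \emph{returning} otherwise. A disc that a returning strand cuts off from $A$ is a \emph{pocket} of that strand.

\paragraph{Homotopy.}
Remove a small open disc, called a \emph{hole}, around each terminal, and let $\Sigma$ be the remaining surface. A routing is then a system of disjoint curves with ends on $\partial\Sigma$. Homotopies take place in $\Sigma$ and fix the ends of curves, and isotopies fix the boundary. For such a system $P$ and a curve $\alpha$, let $\|\alpha\|_P$ be the least number of times that a curve homotopic to $\alpha$ meets $P$. This \emph{norm} is subadditive under concatenation. We use two standard consequences of the bigon criterion~\cite[Section~1.2]{FM12}.
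\begin{enumerate}[label=(T\arabic*)]
\item Given disjoint simple curves $\alpha_1,\dots,\alpha_r$ with ends on $\partial\Sigma\setminus P$, we can isotope $P$ so that it crosses each $\alpha_j$ exactly $\|\alpha_j\|_P$ times.
\item Two systems of disjoint simple curves across an annulus are isotopic if they are homotopic curve by curve.
\end{enumerate}

\paragraph{Homology.}
Let $\mathbb F$ be the free group on $\xi_1,\dots,\xi_k$. An \emph{$\mathbb F$-flow} is a map $\varphi:E(G)\to\mathbb F$ with two properties. It assigns $\xi_i$ to the arcs at $s_i$ and $t_i$. At every other vertex, the clockwise product of the values, inverted on incoming arcs, is $1$. A solution $P$ gives the $\mathbb F$-flow $\varphi_P$ that is $\xi_i$ on $P_i$ and $1$ elsewhere. Fix a terminal face $F_0$ as the outer face. Two $\mathbb F$-flows $\varphi,\psi$ are \emph{homologous} if there is a map $\chi$ from faces to $\mathbb F$ with $\chi(F_0)=1$ and $\psi(e)=\chi(F)^{-1}\varphi(e)\chi(F')$ for every arc $e$ with left face $F$ and right face $F'$.

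\begin{theorem}[Schrijver~\cite{Sch94}; see also {\cite[Corollary~2.1]{LMPSZ20}}]\label{thm:schrijver}
There is a polynomial-time algorithm that, given an instance and an $\mathbb F$-flow $\varphi$, either finds a solution or correctly reports that no solution $P$ has $\varphi_P$ homologous to $\varphi$.
\end{theorem}

\section{Structural tools}\label{sec:tools}

We need four tools. Subsection~\ref{sec:bands} bounds the number of bands in terms of alternation. Subsection~\ref{sec:heights} shows how to change the winding of a linkage in an annulus. Subsection~\ref{sec:nests} describes minimal routings among alternating cycles. Subsection~\ref{sec:star} solves the problem when we know curves that a solution rarely crosses.

\subsection{Corners and bands}\label{sec:bands}

A \emph{corner} of a connected plane digraph is the sector between two consecutive arc ends at a vertex. It is \emph{alternating} if one end is a head and the other a tail, and \emph{consistent} otherwise. Let $2b(v)$ count the alternating corners at a vertex $v$, and $2c(F)$ the consistent corners in a face $F$. There are twice as many corners as arcs, so Euler's formula gives the identity of~\cite[Section~3.1]{LSX26}, which remains valid with loops:
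\begin{equation}\label{eq:euler}
\sum_F\bigl(c(F)-1\bigr)+\sum_v\bigl(b(v)-1\bigr)=-2 .
\end{equation}

Consider a closed disc with disjoint directed chords and some marked boundary points that are not ends of chords. A region between the chords is a \emph{rectangle} if it is bounded by two chords and two unmarked boundary segments. A \emph{band} is a maximal sequence of chords in which consecutive chords bound a rectangle.

\begin{lemma}\label{lem:bands}
Suppose there are $t\ge1$ marks, and the chord ends between any two consecutive marks are all heads or all tails. Then there are fewer than $2t$ bands.
\end{lemma}
\begin{proof}
Assume there is a chord, and contract the boundary to a vertex $v$. Regions become faces and boundary segments become corners. Every alternating corner contains a mark, so at most $t$ faces have $c(F)=0$. By~\eqref{eq:euler}, $\sum_F(c(F)-1)=-1-b(v)<0$. Hence fewer than $t$ faces have $c(F)\ge2$. An unmarked face with $c(F)=1$ is a rectangle, so fewer than $2t$ regions are not rectangles. The regions form a tree whose edges are the chords, and the bands are the edges left after suppressing the rectangles.
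\end{proof}

\subsection{Height functions}\label{sec:heights}

Let $A$ be a terminal-free annulus such that $G$ contains an undirected path across $A$. Draw the universal cover of $A$ as a horizontal strip. The lift of $G$ divides it into \emph{regions}. A \emph{pattern} is a sequence of signs $(\sigma_j)_{j\in\mathbb Z}$ with a specified period $m\ge1$. It is \emph{pure} if it is constant, and \emph{mixed} otherwise. A \emph{height function} with this pattern assigns an integer to each region so that translating a region one turn to the right adds $m$, and:
\begin{enumerate}[label=(H\arabic*)]
\item regions incident with a common vertex have values that differ by at most $1$;
\item if an arc has the values $j-1$ and $j$ on its sides, then $j$ is on its right when $\sigma_j=+$ and on its left when $\sigma_j=-$. We call it an arc of \emph{level} $j$.
\end{enumerate}
We write $f[\alpha]$ for the change of $f$ along a lift of a curve $\alpha$. The difference of two height functions with the same pattern is well defined on $A$ itself.

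A linkage of $m$ paths across $A$ has a natural pattern and height function $f$. Number its lifts from left to right, put $\sigma_j=+$ if lift $j$ goes up, and put $f=j$ between lifts $j$ and $j+1$. This definition also applies to disjoint curves that do not lie in $G$. Every curve $\alpha$ in $A$ with ends off the paths is homotopic to one that meets them $|f[\alpha]|$ times.

Like potentials of planar flows~\cite{KNK93}, the height functions with a given pattern are closed under pointwise maximum and minimum. This is clear for (H1). For (H2), suppose $\max(f,g)$ equals $j$ on the side $x$ of an arc and $j-1$ on the side $y$, say with $f(x)=j$. Then $f(y)=j-1$ by (H1), so the arc has the required direction. The minimum is symmetric.

This gives a short proof of the following variant of the ring rerouting argument of~\cite{CMPP13}. For disjoint circles $\gamma,\gamma'$ around $A$, ``beyond $\gamma$'' means on the side of $\gamma$ not containing $\gamma'$, and vice versa.

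\begin{lemma}\label{lem:twist}
Let $R$ be a linkage of $m$ paths across $A$ with height function $f$, and let $g$ be a height function with the same pattern. Let $\gamma,\gamma'$ be disjoint proper circles around $A$, possibly boundary circles, and let $t\ge1$ be an integer with
\[
\min_{\gamma'}(g-f)-\max_{\gamma}(g-f)\ge(t+1)m .
\]
Then some height function $f'$ with this pattern equals $f$ on and beyond $\gamma$, and $f+tm$ on and beyond $\gamma'$. Its level arcs contain a linkage $R'$ that joins the same pairs as $R$. Every vertex of $R'$ lies on $R$ or between $\gamma$ and $\gamma'$. Moreover, $R'$ is homotopic to the image of $R$ under the $t$-fold Dehn twist between $\gamma$ and $\gamma'$ that adds $tm$ to the heights beyond $\gamma'$.
\end{lemma}
\begin{proof}
Add a multiple of $m$ to $g$ so that $g\le f$ on $\gamma$ and $g\ge f+tm$ on $\gamma'$. The height function $\min(\max(f,g),f+tm)$ equals $f$ on $\gamma$ and $f+tm$ on $\gamma'$. Use it between the circles, and use $f$ and $f+tm$ beyond them. Around each vertex, the resulting function $f'$ agrees with one of these three height functions, so it is a height function.

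Since $f'-f$ is bounded, each level of $f'$ has finitely many arcs. By (H2), arcs of level $j$ alternately enter and leave each interior vertex. They reach the boundary only at the end of lift $j$ of $R$ on the side of $\gamma$, and at the end of lift $j-tm$ on the side of $\gamma'$. Hence they contain a directed path between these two points. Choose such a path for $j=1,\dots,m$, and take translates for the other levels. Different levels are vertex-disjoint by (H1), so the paths project to a linkage $R'$. Its pairing and homotopy class are determined by the ends of the lifts, and are as claimed. Beyond the two circles, the level arcs of $f'$ are those of $f$.
\end{proof}

\begin{lemma}\label{lem:compute}
Given a pattern, we can find a height function, or decide that none exists, in time polynomial in $m$ and the size of $G\cap A$.
\end{lemma}
\begin{proof}
Let $A\setminus G$ have $r$ components. Choose one lift of each so that the chosen regions form a connected set. After adding a multiple of $m$, their values lie in $[-r,m+r]$. Conditions (H1) and (H2) give constraints on one or two of these values, each closed under maximum. Such a system is solved as in~\cite{JC95}. Repeatedly discard a candidate value that cannot be extended to satisfy some single constraint. If every region keeps a value, then the largest remaining values satisfy all constraints.
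\end{proof}

\subsection{Routings in a nest}\label{sec:nests}

A \emph{nest} is a sequence $C_1,C_2,\dots$ of vertex-disjoint concentric directed cycles in which consecutive cycles have opposite orientations. Let $\CC$ be a union of vertex-disjoint directed cycles. A routing $P$ is \emph{$\CC$-minimal} if every routing in $P\cup\CC$ with the same pairing uses all arcs of $P$ outside $\CC$.

In this subsection, $P$ is $\CC$-minimal, and $A$ is a terminal-free disc or annulus whose boundary avoids $\CC$. We fix a nest of cycles of $\CC$ in $A$, concentric with the boundary and numbered starting from a boundary circle $\lambda$. The first lemma is a step from~\cite[Section~2.1]{CMPP13}.

\begin{lemma}\label{lem:pocket}
Let $R$ be a returning strand with ends on $\lambda$ that meets $C_j$, where $j\ge3$, and let $\Delta$ be a pocket of $R$. Then another returning strand inside $\Delta$ meets $C_{j-2}$.
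\end{lemma}
\begin{proof}
Pick $x\in R\cap C_j$. For $i\in\{j-1,j-2\}$, the cycle $C_i$ separates $x$ from $\lambda$. So it contains a chord of $\Delta$, with ends on $R$, that separates $x$ from $\Delta\cap\lambda$. Take the chord nearest to $\lambda$. The side of this chord facing $\Delta\cap\lambda$ is the side of $C_i$ containing $\lambda$. As the two cycles have opposite orientations, one of the two chords leads from a vertex before $x$ on $R$ to a vertex after $x$.

If the interior of this chord avoided $P$, we could shortcut $R$ along it. The omitted subpath joins two different cycles of $\CC$, so it has an arc outside $\CC$, contradicting minimality. Thus another strand meets the chord. It lies in $\Delta$, so it is returning, and it meets $C_{j-2}$.
\end{proof}

The next lemma is the parity argument of Adler et al.~\cite{Adler17}, which was adapted to digraphs in~\cite{CMPP13}. We prove the form that we need.

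\begin{lemma}\label{lem:shortcut}
Let $A$ be an annulus, let $V_1,\dots,V_{2^k}$ be consecutive crossing strands, and let $W$ be the closed strip from $V_1$ to $V_{2^k}$ containing them. Among any $2^k$ consecutive cycles of the nest, some cycle meets a returning strand in $W$.
\end{lemma}
\begin{proof}
Suppose not. For each prefix of the sequence of strands, including the empty one, record the parity of the number of strands on each path of $P$. Two prefixes have the same record. Hence some nonempty interval of strands contains an even number from every path. Rename these strands $V_1,\dots,V_\ell$ and shrink $W$ accordingly. Along each path, pair its first of these strands with its second, its third with its fourth, and so on.

Removing from $W$ small neighborhoods of the pockets leaves a disc that $P$ meets exactly in $V_1,\dots,V_\ell$. For each pair $(V,V')$, a subpath of $P$ outside this disc leads from the end of $V$ to the start of $V'$. These subpaths are disjoint, so their pairs of ends do not interleave on $\partial W$. Exchanging the two ends of every strand reverses the cyclic order. Therefore the \emph{requests} (start of $V$, end of $V'$) do not interleave either. We will join the requests by disjoint paths in $W$, using only the strands $V_i$ and the given cycles. Substituting these paths into $P$ preserves the pairing and omits an arc that crosses $\partial A$, a contradiction.

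First consider an ideal grid with $\ell$ columns directed like the strands and $2^k$ rows directed like the cycles. Give each request two consecutive rows of its own. Route it along its first column, the row of the correct direction, and its second column. Requests with both ends at the bottom get the lowest rows, inner requests lower than outer ones. Requests with both ends at the top are treated symmetrically. The others get the rows in between. Viewed from the bottom, those that move right come first, from right to left, followed by those that move left, from left to right. As the requests do not interleave, these grid paths are disjoint.

In $G$, a strand may meet a cycle many times, so we transfer the paths as follows. For each point of $W$, record the strand $V_i$ on which it lies or the two between which it lies, and do likewise for the cycles. This \emph{position} is a vertex, an edge, or a cell of the grid. Points just outside $V_1$ and $V_\ell$ get the left and right margins of the grid. Fix a grid path $\Gamma$. Color the cells and margins on its left black and the others white, and color points by their positions.

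Consider an arc of $G$ in $W$ whose sides have different colors. Its position and those of its ends lie on $\Gamma$. We claim that black is on its left. This is clear if its position is an edge. Otherwise the arc is shared by a strand and a cycle. Its left side is then the cell to the left of both the column and the row, and this cell is on the left of every directed grid path through their common vertex. By the claim, the arcs between black and white are balanced at every vertex except the two ends of the request, so they contain the required directed path. Disjoint grid paths give disjoint paths in $G$.
\end{proof}

From now on we fix
\[
r=\bigl\lceil\sqrt{\log_2 n}\,\bigr\rceil+1,\qquad d=5^r\,2^{k+3}=2^{O(k+\sqrt{\log n})}.
\]

\begin{lemma}\label{lem:nest}
Suppose the nest has at least $d$ cycles. Then $P$ has fewer than $2^k$ crossing strands in $A$, and no returning strand with ends on $\lambda$ meets $C_d$.
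\end{lemma}
\begin{proof}
Let $\lambda_0=\lambda$, and let $\lambda_i$ be a proper circle just beyond $C_i$ that avoids $\CC$. A \emph{zone of height $z$} is the annulus between some $\lambda_i$ and $\lambda_{i+z}$. For $0\le i\le r$, put $z_i=5^i2^{k+2}$, and let $\nu_i$ be the maximum number of crossing strands in a zone of height $z_i$. We claim that
\begin{equation}\label{eq:growth}
\nu_{i+1}\ge2^k\quad\Longrightarrow\quad\nu_i\ge5^i\nu_{i+1}.
\end{equation}

Take a zone attaining $\nu_{i+1}$, and split it into five zones of height $z_i$. Form at least $\nu_{i+1}/2^{k+1}$ disjoint groups of $2^k$ consecutive crossing strands. By Lemma~\ref{lem:shortcut}, the strip of each group contains a returning strand that meets a cycle of the middle fifth. For at least half of the groups this strand starts on the same boundary circle, say the bottom one. Repeated use of Lemma~\ref{lem:pocket} gives, in each of these strips, $z_i/2$ nested returning strands that pass beyond the bottom fifth. Each of them contains two crossing strands of the bottom fifth. Hence $\nu_i\ge z_i\nu_{i+1}/2^{k+2}$, proving~\eqref{eq:growth}.

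If $\nu_r\ge2^k$, then $\nu_0\ge5^{r(r-1)/2}>n$. This is impossible, since different crossing strands contain different vertices of the cycles. Thus $\nu_r<2^k$, and the first assertion follows because $d=2z_r$. If a returning strand met $C_d$, Lemma~\ref{lem:pocket} would give $2^k$ strands reaching from $\lambda$ to $C_{z_r+1}$. This also contradicts $\nu_r<2^k$.
\end{proof}

\subsection{Problem with a rarely crossed star}\label{sec:star}

A \emph{star} consists of $2k-1$ disjoint simple proper curves through the interior of $\Sigma$ that join one hole to each of the other holes. Cutting $\Sigma$ along a star gives a disc. The following enumeration goes back to~\cite{Sch94}.

\begin{lemma}\label{lem:star}
Suppose we are given a star and an integer $B\ge2$ such that some solution $P$ has $\|\alpha\|_P\le B$ for all curves $\alpha$ of the star. Then we can find a solution in time $(kB)^{O(k)}$ times a polynomial in the input size.
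\end{lemma}
\begin{proof}
For a curve $\alpha$, let $\omega(\alpha)\in\mathbb F$ be the word that has $\xi_i$ for each crossing of $P_i$ from left to right, and $\xi_i^{-1}$ for each opposite crossing. It is invariant under homotopy of $\alpha$. If $\alpha$ has its ends on $\partial\Sigma$, it is also invariant under isotopy of $P$.

Isotope $P$ as in (T1) and cut along the star. Then $P$ becomes a set of disjoint chords of a disc. Their ends lie on $O(k)$ \emph{sides}, namely the two copies of each curve of the star and the $2k$ ends of $P$. No chord joins a side to itself, since we could otherwise remove two crossings. The pairs of sides joined by chords form an outerplanar graph. So there are $O(k)$ such pairs, each joined by at most $B$ chords. We try all $(kB)^{O(k)}$ choices of pairs and multiplicities. The correct choice determines the chords, and tracing them gives $\omega$ on the star. We can then compute $\omega$ on any curve with ends on $\partial\Sigma$, by pushing each of its passages through the disc onto the boundary of the disc.

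Now return to the original drawing of $P$. Choose a point $x_F$ in each face $F$ and a curve $\delta_F$ from $\partial\Sigma$ to $x_F$. For terminal faces, take $x_F\in\partial\Sigma$ and $\delta_F$ constant. For an arc $e$ with left face $F$ and right face $F'$, let $e^*$ lead from $x_F$ to $x_{F'}$ and cross $G$ just once, passing $e$ from left to right. We can compute
\[
\varphi(e):=\omega(\delta_F\,e^*\,\delta_{F'}^{-1})=\omega(\delta_F)\,\varphi_P(e)\,\omega(\delta_{F'})^{-1}.
\]
This is an $\mathbb F$-flow homologous to $\varphi_P$, so Theorem~\ref{thm:schrijver} returns a solution. Choices that do not produce an $\mathbb F$-flow are skipped.
\end{proof}

\section{The skeleton}\label{sec:skeleton}

In this section we delete unnecessary arcs and cut the sphere along curves of small alternation. Draw a small circle around every vertex of $G$; for a terminal, use the boundary of its hole. Choose a center in each face, and join it by a spoke to the circle in each corner of that face. Subdivide the result to obtain a simple plane graph $J$ whose edges each cross at most one arc.

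A \emph{gate} is a path in $J$ of one of two kinds. A \emph{wide} gate is crossed by all arcs from the same side. A \emph{narrow} gate lies on one small circle, so a linkage crosses it at most twice. By the Jordan curve theorem, a directed cycle crosses a wide gate at most once. Since the cycles of a nest are disjoint and alternate, a gate of either kind meets at most one of them.

For a face $F$, put $X_0(F)=\{F\}$. To obtain $X_i(F)$, first add all faces that share a vertex with a face of $X_{i-1}(F)$. Then close the set under crossing arcs from left to right if $i$ is odd, and from right to left if $i$ is even. The center of each face of $X_i(F)$ is joined to the center of a face of $X_{i-1}(F)$ by at most three gates.

An \emph{$i$-component} for $F$ is a component $Y$ of the dual graph after deleting $X_i(F)$, where $i\ge1$. Both $Y$ and its complement are connected in the dual, so $Y$ is bounded by a cycle of $G$. The closure step makes this cycle directed, with orientation determined by the parity of $i$. All faces around its vertices belong to $X_{i+1}(F)$. Thus nested components with consecutive indices are bounded by a nest.

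\begin{lemma}\label{lem:reduce}
If one $d$-component for $F$ contains all terminal faces, then deleting an arc incident with $F$ does not change the answer.
\end{lemma}
\begin{proof}
There is a nest $\CC$ of $d$ cycles around $F$, contained in a terminal-free disc. A solution with the fewest arcs outside $\CC$ is $\CC$-minimal. All its strands in the disc are returning. By Lemma~\ref{lem:nest}, they avoid the innermost cycle, and hence all arcs incident with $F$.
\end{proof}

We call a connected instance \emph{reduced} if Lemma~\ref{lem:reduce} applies to no face.

\begin{lemma}\label{lem:skeleton}
For a reduced instance, we can compute in polynomial time a subgraph $S$ of $J$ and at most $4k$ disjoint terminal-free annuli, called \emph{rings}, each with a concentric subannulus, called its \emph{core}, such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $S$ contains the boundaries of the holes and cores and avoids their interiors, and the union of $S$, the holes, and the cores is connected;
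\item $S$ is divided into $d^{O(1)}$ gates that meet only at their ends, each designated as wide or narrow, and the boundaries of the holes consist of narrow gates;
\item each ring contains three nests of $d$ cycles around it, one inside the core and one on each side of the core, and the union $\CC$ of all these nests meets no wide gate.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the components for $F_0$ that contain a terminal face. Their sets of terminal faces form a laminar family, so at most $4k$ different sets occur. The components with a given set form a \emph{chain} $Y_p\supset\dots\supset Y_q$, where $Y_i$ is an $i$-component with boundary $C_i$. The open annulus between $C_p$ and $C_q$ has no terminal, and these annuli are disjoint for different chains. Call a chain \emph{long} if $q-p>100d$.

\smallskip\noindent\emph{Rings and cores.}
Fix a long chain and $i\in\{p+30d,\,q-30d\}$. We find a cycle of $J$ with $O(d)$ gates that lies between $C_{i-10d}$ and $C_{i+10d}$ and separates them. Take a face $F$ between $C_i$ and $C_{i+1}$. Every walk of at most $3d+3$ gates from its center stays between $C_{i-10d}$ and $C_{i+10d}$. In particular, $X_d(F)$ contains no terminal face. Since the instance is reduced, the boundary $C$ of some $d$-component for $F$ separates two terminals. Fix a curve between these terminals, and call a closed walk \emph{odd} if it crosses this curve an odd number of times.

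Follow $C$ in $J$, using the circles of its vertices and the spokes of the adjacent faces of $X_d(F)$. This closed walk is odd. Join each of its vertices to the center of $F$ by at most $3d+2$ gates. Each edge of the walk now yields a closed walk of at most $6d+5$ gates, and one of these is odd. While this walk repeats a vertex, split it there and keep an odd part; this does not increase the number of gates. We end with an odd cycle. It separates two terminals, so it goes around the annulus, as required.

The cycles for the two values of $i$ bound the core. The ring is bounded by proper circles next to $C_p$ and $C_q$, between them. The three nests begin with $C_{p+1}$, $C_{p+40d+1}$, and $C_{q-d}$.

\smallskip\noindent\emph{Connections.}
Fix a hole in $F_0$ as the root. With each other hole associate its terminal face. With each core associate a face of $Y_{p+40d}$ incident with $C_{p+40d}$. For such a face, let $\ell$ be least such that it belongs to $X_\ell(F_0)$. Consider the chains of the components containing it, excluding the chain of the core itself.

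If one of these chains is long, take the last such chain, and let $q'$ be its last index. Then $\ell-q'=O(kd)$. So a walk of $O(kd)$ gates leads back to $X_{q'-40d}(F_0)$, and it meets the core of that chain. If none is long, then $\ell=O(kd)$, and a walk of $O(kd)$ gates leads to the root. These $O(k)$ walks connect all holes and cores. Shortcut them to paths.

Let $K$ be the union of the closed holes and cores. While $K$ is disconnected, add to it a minimal subpath of one of these paths that joins two components of $K$. Let $S$ consist of the $O(k)$ added paths and the boundaries of the holes and cores. After splitting gates at the ends of the added paths, $S$ has $O(k^2d)$ gates. Each of the $O(kd)$ cycles of $\CC$ crosses each wide gate at most once. Make every edge with such a crossing a narrow gate of its own. As $k\le d$, there are $d^{O(1)}$ gates in total.
\end{proof}

We call $S$ the \emph{skeleton}. By (i), the rest of the sphere outside $S$, the holes, and the cores consists of open discs, which we call \emph{cells}.

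\section{Comparing a solution with a flow}\label{sec:compare}

Fix a reduced instance that has a solution, together with its skeleton. The \emph{cost} of a routing is the number of its crossings with wide gates. Let $Q$ be a routing of minimum cost and, subject to this, with the fewest arcs outside $\CC$. It can be computed as a minimum-cost flow with unit vertex capacities. For the analysis, let $P$ be optimal in the same sense among solutions. Then $\cost(Q)\le\cost(P)$. Since arcs of $\CC$ cost nothing, both $P$ and $Q$ are $\CC$-minimal.

\subsection{Spirals}

Let $\beta$ be a proper subcurve of a wide gate, and let $x_1,\dots,x_M$ be its crossings with $P$, in order. If $P$ returns to $\beta$ after $x_i$, let $x_{\pi(i)}$ be the first return, and call the subpath between them the \emph{turn} at $i$. Cutting the sphere along $\beta$ gives a disc in which the turns are disjoint chords from one copy of $\beta$ to the other. Hence $\pi$ is increasing. Its domain and its range each miss at most $k$ indices, so $1\le|\pi(i)-i|\le k$.

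Call $i$ \emph{clean} if $\pi(i+1)=\pi(i)+1$ and the region $R_i$ between the turns at $i$ and $i+1$ contains no terminal and no end of a gate. Then $P$ avoids the interior of $R_i$. The regions are disjoint, so all but $d^{O(1)}$ indices are clean. A \emph{run} is an interval $[u,v]$ such that $v-u\ge8k$ and $u,\dots,v-1$ are clean.

On a run, $\pi(i)=i+m$ for a constant $m$. Reversing $\beta$ if necessary, we have $1\le m\le k$. The closed regions $R_u,\dots,R_{v-1}$ together form the rectangle $[u,v]\times[0,1]$ with $(y,1)$ glued to $(y+m,0)$ whenever both points exist. Here $P$ consists of the lines with integral $y$, and $\beta$ runs along the top and bottom sides. The function $\rho(y,\theta)=y+m\theta$ respects the gluing. The \emph{spiral} of the run is the annulus
\[
A=\{\,u+m+\tfrac12\le\rho\le v-\tfrac12\,\},
\]
perturbed to have proper boundary. It contains no hole and no end of a gate. The strands of $P$ in $A$ are $m$ crossing strands with the same direction. The curve $\beta_A=\beta\cap A$ joins the two boundary circles, lies between $x_u$ and $x_v$, and is crossed $v-u-m-1$ times by $P$.

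\begin{lemma}\label{lem:spiral}
Some $m$ crossing strands of $Q$ in $A$ together cross $\beta_A$ at least $v-u-6k$ times. Moreover, every crossing strand of $Q$ in $A$ meets $\beta_A$.
\end{lemma}
\begin{proof}
The routings $P$ and $Q$ have the same sources and sinks, so they have the same net flow across $A$. Hence we can choose $m$ crossing strands of $Q$ with the same direction as those of $P$. Let $f$ and $g$ be the height functions of the strands of $P$ and of the chosen strands. Orient $\beta_A$ so that $f[\beta_A]=v-u-m-1$, and let it lead from the boundary circle $\lambda$ to $\lambda'$.

Suppose that $g[\beta_A]\le f[\beta_A]-4m$. Along a boundary circle both functions are monotone and gain $m$ per turn, so $g-f$ varies there by at most $m$. Thus $\min_\lambda(g-f)-\max_{\lambda'}(g-f)\ge2m$. Lemma~\ref{lem:twist} gives a height function $f'$ equal to $f+m$ on $\lambda$ and to $f$ on $\lambda'$. It also gives new strands, which turn $P$ into another solution $P'$.

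Let $\alpha$ be a component of the intersection of a wide gate with $A$. Its ends lie on $\partial A$. The pattern is pure, so $P$ crosses $\alpha$ exactly $|f[\alpha]|$ times and $P'$ crosses it at most $|f'[\alpha]|$ times. If both ends of $\alpha$ lie on the same circle, these numbers are equal. Otherwise orient $\alpha$ from $\lambda$ to $\lambda'$. It is equal to or disjoint from $\beta_A$, so $f[\alpha]\ge f[\beta_A]-m\ge m$. Hence $|f'[\alpha]|=f[\alpha]-m$. The second case occurs for $\alpha=\beta_A$, so $\cost(P')<\cost(P)$, a contradiction.

Therefore $g[\beta_A]>v-u-5m-1\ge v-u-6k$, which proves the first assertion. If some crossing strand of $Q$ avoided $\beta_A$, then every other crossing strand, being disjoint from it, would have signed crossing number $-1$, $0$, or $1$ with $\beta_A$. This would give $g[\beta_A]\le m<v-u-6k$.
\end{proof}

Every proper closed curve has the same signed number of crossings with $P$ as with $Q$. So there is a function $\eta$ on the faces such that, for every proper curve $\alpha$, the change $\eta[\alpha]$ is the signed number of crossings with $P$ minus that with $Q$.

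\begin{corollary}\label{cor:counts}
On every subcurve of a gate, the numbers of crossings with $P$ and with $Q$ differ by at most $d^{O(1)}$. Consequently, $\eta$ varies by at most $d^{O(1)}$ on each component of $S$.
\end{corollary}
\begin{proof}
Only a subcurve $\beta$ of a wide gate needs an argument. It has $d^{O(1)}$ maximal runs, and they cover all but $d^{O(1)}$ indices. Their curves $\beta_A$ are disjoint, so Lemma~\ref{lem:spiral} gives $|Q\cap\beta|\ge|P\cap\beta|-d^{O(1)}$. Apply this bound to the other wide gates and to the two remaining parts of the gate containing $\beta$. Since $\cost(Q)\le\cost(P)$, we also get $|Q\cap\beta|\le|P\cap\beta|+d^{O(1)}$. The second assertion follows because all crossings on a wide gate have the same sign.
\end{proof}

\subsection{Rings}

Consider a ring. By Lemma~\ref{lem:nest}, $P$ has $m<2^k$ crossing strands in it, and the returning strands and their pockets avoid the core. We call the ring \emph{empty} if $m=0$; then $P$ avoids the core. Otherwise the crossing strands have a pattern and a height function $f$, and we call the ring \emph{pure} or \emph{mixed} according to the pattern. By working in the ring with the pockets removed, we get
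\begin{equation}\label{eq:core}
\|\alpha\|_P\le|f[\alpha]|\qquad\text{for every proper curve $\alpha$ in the core.}
\end{equation}

A nonempty ring gets a \emph{reference} $g$, a height function that depends only on the pattern and on $Q$. In a mixed ring, $g$ is the output of Lemma~\ref{lem:compute}. In a pure ring, $g$ counts the signed crossings with all strands of $Q$, with the sign required by (H2). This is a height function because $Q$ is a linkage with the same net flow across the ring as $P$.

\begin{lemma}\label{lem:ring}
In a nonempty ring, $g-f$ varies by at most $d^{O(1)}$ on each boundary circle of the core. If the ring is mixed, then also $|f[\alpha]|\le d^{O(1)}$ for every subcurve $\alpha$ of such a circle.
\end{lemma}
\begin{proof}
In a pure ring, $g-f$ agrees on the core with $\pm\eta$ up to a constant, and Corollary~\ref{cor:counts} applies. In a mixed ring, consider any height function with the given pattern. Along a narrow gate it changes by at most $1$. Along a wide gate, (H2) allows it to pass levels of one sign only upwards, and levels of the other sign only downwards. Both signs occur in every period, so it changes by less than $m$. Sum these bounds over the gates, for both $f$ and $g$.
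\end{proof}

\subsection{Subpaths of the flow}

A \emph{chord} of $Q$ is a subpath between consecutive points of $Q\cap S$. It either lies in a cell or is a strand of a core. A subpath of $Q$ with ends on $S$ is \emph{admissible} if it contains no crossing strand of a core. Its ends then lie in the same component of $S$.

\begin{lemma}\label{lem:admissible}
Every admissible subpath $\alpha$ of $Q$ satisfies $\|\alpha\|_P\le d^{O(1)}$.
\end{lemma}
\begin{proof}
Let $\alpha'$ be a proper curve running just to the left of $\alpha$, with ends on $S$. It avoids $Q$, and $\|\alpha\|_P\le\|\alpha'\|_P+2$. By Corollary~\ref{cor:counts}, its signed number of crossings with $P$, which is $\eta[\alpha']$, has absolute value at most $d^{O(1)}$. We first treat three special cases.

\smallskip\noindent\emph{Case 1: $\alpha$ lies in a spiral.}
All strands of $P$ cross the spiral in the same direction, so $\|\alpha'\|_P\le|\eta[\alpha']|$.

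\smallskip\noindent\emph{Case 2: $\alpha$ is a returning strand of a core.}
An empty ring needs no argument. In a pure ring, $|f[\alpha']|=|\eta[\alpha']|$. In a mixed ring, $\alpha'$ is homotopic to a subcurve of a boundary circle of the core, and Lemma~\ref{lem:ring} bounds $|f[\alpha']|$. In both cases we conclude by~\eqref{eq:core}.

\smallskip\noindent\emph{Case 3: $\alpha$ is a chord in a cell.}
Cut the cell out as a closed disc. Mark the ends of all gates on its boundary, and put a mark on each side of every crossing of $P$ with a narrow gate. By Lemma~\ref{lem:bands}, the chords of $P$ in this disc form $d^{O(1)}$ bands. The norm of $\alpha$ is at most two plus the number of these chords that separate its ends.

Within one band, the separating chords are consecutive. If there are at least two, their tails are consecutive crossings on one wide gate $\beta$. Suppose these crossings include a run $[u,v]$. For $u\le i<v$, the rectangle between the chords starting at $x_i$ and $x_{i+1}$ lies in $R_i$. Some subpath of $\alpha$ passes through these rectangles between the chord at $x_u$, where $\rho\le u+m$, and the chord at $x_v$, where $\rho\ge v$. It contains a crossing strand of the spiral that avoids $\beta$, contradicting Lemma~\ref{lem:spiral}. Hence the crossings include no run, and the band has only $d^{O(1)}$ separating chords.

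\smallskip\noindent\emph{The general case.}
For every maximal run of every wide gate, select the $m$ strands given by Lemma~\ref{lem:spiral}. These $d^{O(1)}$ strands may overlap, but the curves $\beta_A$ are disjoint. So the selected strands contain at least
\[
\cost(P)-d^{O(1)}\ge\cost(Q)-d^{O(1)}
\]
distinct crossings of $Q$ with wide gates. Thus they contain all but $d^{O(1)}$ points of $Q\cap S$. A chord that is not contained in a selected strand either has an uncovered end or contains an end of a selected strand, so there are $d^{O(1)}$ such chords. Therefore $\alpha$ is a concatenation of $d^{O(1)}$ admissible subpaths, each of which is a single chord or lies in a spiral. The three cases and subadditivity complete the proof.
\end{proof}

\section{The algorithm}\label{sec:algorithm}

We keep the notation of Section~\ref{sec:compare}. To compute the references we must guess the patterns of the rings. A pattern can have period close to $2^k$, so we cannot try all sign sequences. However, few of them can occur.

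\begin{lemma}\label{lem:patterns}
In time $2^{O(k^2)}$ we can list assignments that give each ring a pattern or declare it empty, such that one of them is correct for $P$.
\end{lemma}
\begin{proof}
Two distinct consecutive crossing strands of a ring lie on different paths of $P$. Indeed, two consecutive cycles of the nest in the core contain subpaths across the gap between the strands, one in each direction. Their interiors avoid $P$, since returning strands avoid the core. If the strands lay on one path, one of these subpaths would be a shortcut. It would omit an arc crossing the boundary of the ring, contradicting $\CC$-minimality.

In each nonempty ring, choose a circle that meets every crossing strand once and avoids the rest of $P$. Cut the sphere along these circles, and shrink each resulting boundary circle to a vertex. The pieces of $P$ become the edges of a plane multigraph with at most $10k$ vertices, including the terminals. By the first paragraph, no loop has consecutive ends at its vertex. So no connected component has a face of length one. By Euler's formula, the edges fall into $O(k)$ classes of parallel edges, where consecutive edges of a class bound a face of length two in their component.

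A class joins two intervals of edge ends in reverse order. It is described by its size and the first position of each interval. There are $O(k2^k)$ edge ends, so there are $2^{O(k^2)}$ choices for the numbers of strands and the classes. For each choice, trace the paths from the sources and read off the direction of every strand. Discard inconsistent choices.
\end{proof}

\begin{lemma}\label{lem:build}
There is an absolute constant $c$ with the following property. Given $Q$ and the correct assignment of patterns, we can compute in time $(nd)^{O(1)}$ a star for which some solution $P'$ has $\|\alpha\|_{P'}\le d^{c}$ for all curves $\alpha$ of the star.
\end{lemma}
\begin{proof}
Compute the references. In each core choose a simple proper curve $\kappa$ that joins the two boundary circles and avoids the returning strands of $Q$ in the core. One extra turn of $\kappa$ around the core changes $g[\kappa]$ by $\pm m$. So in a nonempty ring we can arrange $|g[\kappa]|<m$, using polynomially many turns.

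The skeleton, the admissible chords of $Q$, and the curves $\kappa$ form a connected plane graph. Its vertices are the ends of gates, the points of $Q\cap S$, and the ends of the curves $\kappa$. By Lemma~\ref{lem:nest}, $Q$ has fewer than $2^k$ crossing strands in each core. Hence the admissible chords form $O(k2^k)$ disjoint paths, possibly single points, that cover $Q\cap S$. Extend these paths to a spanning tree $T$. It has only $d^{O(1)}$ other edges.

Choose a vertex of $T$ on the boundary of each hole. Push $T$ slightly into the interior of $\Sigma$, and reattach the chosen vertices to the boundary by short segments. Drawing side by side the tree paths from one hole to all others gives a star. Up to this perturbation, each of its curves is a concatenation of $d^{O(1)}$ pieces of three kinds: subcurves of gates whose interiors avoid $Q$, admissible subpaths of $Q$, and curves $\kappa$. With respect to $P$, pieces of the first two kinds have norm at most $d^{O(1)}$, by Corollary~\ref{cor:counts} and Lemma~\ref{lem:admissible}.

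To handle the third kind we change the solution. Consider a nonempty ring. By Lemma~\ref{lem:ring}, the values of $g-f$ on the two boundary circles of the core span two intervals of length at most $d^{O(1)}$. If the distance $\delta$ between the intervals is at least $2m$, apply Lemma~\ref{lem:twist} to the crossing strands with $t=\lfloor\delta/m\rfloor-1$. New vertices are used only inside the core, so the new strands avoid the returning strands. Doing this in all rings gives a solution $P'$. By (T2), applied in each ring with the pockets removed, $P'$ is isotopic to $P^*=\tau(P)$, where $\tau$ is the product of the corresponding Dehn twists inside the cores. So $P'$ and $P^*$ give the same norms on the star, and it suffices to bound the norms of the pieces with respect to $P^*$.

A piece of the first two kinds is homotopic to a curve that avoids the interiors of the cores. The twist $\tau$ therefore preserves its homotopy class and its norm. In a nonempty ring, let $f^*$ be the height function of the crossing strands of $P^*$. The two intervals for $g-f^*$ are at distance less than $2m$. The argument for~\eqref{eq:core} applies to $P^*$ and gives
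\[
\|\kappa\|_{P^*}\le|f^*[\kappa]|\le|g[\kappa]|+2m+d^{O(1)}\le d^{O(1)}.
\]
In an empty ring, $\kappa$ avoids $P^*$. Subadditivity now proves the lemma.
\end{proof}

The complete algorithm is the following procedure.

\begin{mdframed}[linewidth=.5pt,innertopmargin=8pt,innerbottommargin=8pt]
\noindent\textbf{Procedure \textsc{Route}$(G,s_1,t_1,\dots,s_k,t_k)$.}
\begin{enumerate}[label=\arabic*.]
\item \textbf{Preprocessing.} Apply Lemma~\ref{lem:reduce} exhaustively. Whenever the digraph becomes disconnected, return \textsc{No} if a terminal pair is separated, and otherwise solve each component with terminals as a separate instance.
\item Compute the skeleton and the rings by Lemma~\ref{lem:skeleton}.
\item Compute the routing $Q$. If no routing exists, return \textsc{No}.
\item For each assignment listed by Lemma~\ref{lem:patterns}:
\begin{enumerate}[label=(\alph*)]
\item Compute the references, and skip the assignment if one of them does not exist.
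\item Build the star of Lemma~\ref{lem:build}.
\item Run the algorithm of Lemma~\ref{lem:star} with $B=d^c$. If it finds a solution, return it.
\end{enumerate}
\item Return \textsc{No}.
\end{enumerate}
\end{mdframed}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Step~1 preserves the answer and leaves at most $k$ reduced instances. Any linkage returned in Step~4 is a solution, by Theorem~\ref{thm:schrijver}. Conversely, suppose a reduced instance has a solution. By Lemma~\ref{lem:patterns}, some assignment is correct for $P$. For this assignment the references exist, and by Lemma~\ref{lem:build} the star satisfies the hypothesis of Lemma~\ref{lem:star}. Hence a solution is returned.

Steps~1--3 take polynomial time. Step~4 considers $2^{O(k^2)}$ assignments and spends $d^{O(k)}n^{O(1)}$ time on each. Since $2k\sqrt{\log n}\le k^2+\log n$, we have
\[
d^{O(k)}=2^{O(k^2+k\sqrt{\log n})}\le2^{O(k^2)}n^{O(1)}.
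\]
The total running time is therefore $2^{O(k^2)}n^{O(1)}$.
\end{proof}

\section{Conclusion and open problems}\label{sec:conclusion}

We showed that \textsc{Disjoint Paths} on planar digraphs can be solved in time $2^{O(k^2)}n^{O(1)}$. The amount of guessing is governed by alternation alone. Where many paths run side by side in one direction, a minimum-cost flow already determines their homotopy up to a small error.

We leave two questions. First, can the dependence on $n$ be made linear, as it was for undirected planar graphs~\cite{COO23}? A natural first step is to prove Lemma~\ref{lem:nest} with $d=2^{O(k)}$. Second, does a similar bound hold for digraphs on a fixed surface? Our analysis of spirals uses that the return map $\pi$ is increasing, and this already fails on the torus.

\end{document}
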